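# Anti-classification of nonsingular Bernoulli shifts of type $III_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that isomorphism of ergodic probability preserving transformations is Borel reducible to conjugacy of conservative nonsingular Bernoulli shifts on two symbols. Hence the latter relation is complete analytic and, in particular, not Borel. The shifts used in the reduction are equilibrial and of type $III_1$. All of them are skew products over one fixed Bernoulli shift.

## 0. Introduction

This paper concerns the conjugacy problem for nonsingular Bernoulli shifts. Let $T$ be the left shift on $X:=\{0,1\}^{\mathbb Z}$. By a *Bernoulli shift* we will mean a system $(X,\mu,T)$ in which $\mu=\bigotimes_i\mu_i$ has non-degenerate marginals, $\mu_i$ is the fair coin for $i\le1$, and $T$ is $\mu$-nonsingular. These are the equilibrial shifts of Danilenko and Lemańczyk [DaLe]. A *conjugacy* is an equivariant isomorphism of measure classes.

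Conservative examples without an equivalent invariant probability go back to Krengel [Kr] and Hamachi [Ha]. Kosloff [Ko] proved that every such example is of type $III_1$ and that its Maharam extension is a $K$-automorphism; see [DaLe] and [BKV] for wider classes of marginals. In particular, these shifts are all orbit equivalent. With infinite alphabets many orbit equivalence classes occur [BeVa].

Much less is known about conjugacy. In the probability preserving case entropy is a complete invariant [Or], and Problems 2–4 of [DaLe, §10] ask for the first steps of a nonsingular counterpart. The ergodic index separates infinitely many conjugacy classes [VaWa], [KoSo]. We show that no classification comparable to Ornstein's exists.

**Theorem 6.2 and Corollary 6.3.** *There is a Borel map $S\mapsto\mu^S$ from the ergodic measure preserving transformations of $[0,1]$ to the conservative Bernoulli shifts of type $III_1$ such that $(X,\mu^S,T)$ and $(X,\mu^{S'},T)$ are conjugate if and only if $S$ and $S'$ are isomorphic. Consequently, conjugacy of conservative Bernoulli shifts of type $III_1$ is complete analytic and is not classifiable by countable structures.*

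Complete analyticity was proved for ergodic probability preserving transformations by Foreman, Rudolph and Weiss [FRW], and for $K$-automorphisms by Gerber and Kunde [GeKu]. Without an invariant measure it thus occurs already for independent coin tosses.

We deduce this from a realization theorem (Theorem 6.1). For a compact family of ergodic actions of an amenable group $\Gamma$, we construct a Bernoulli shift with an ergodic $\Gamma$-valued cocycle $c$. The skew product by $c$ with any action of the family is again conjugate to a Bernoulli shift, and it determines that action. All these shifts share the Radon–Nikodym cocycle of the base. Hence they have the same critical dimensions (cf. Problem 4 of [DaLe]).

The idea is as follows. A conjugacy asymptotically preserves the ratios of sums of Radon–Nikodym derivatives over long intervals. We choose the marginals so that these ratios spell out a sequence in $\Gamma$, which defines $c$. The point of the fibre has to be determined by $x\in X$ and yet be invisible in these ratios.

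The difficulty is that the logarithm of the derivative is a sum of independent terms. We overcome it with *additive randomized encodings*, a cryptographic notion introduced in [HIKR] and shown in [BEGI] to exist for all functions. Such encodings need a fixed list of participants, whereas slowly varying marginals supply only a Poisson number of anonymous ones. Lemma 2.2 and Proposition 2.3 bridge this gap.

The paper is organized as follows. Section 1 contains general lemmas on nonsingular transformations. Section 2 is finite probability. In Section 3 we define a family of Bernoulli shifts, and in Section 4 we replace them by simpler models. In Section 5 we study the base shift and its cocycle. The main results are proved in Section 6, and Section 7 lists some open problems.

## 1. Nonsingular transformations and their decorations

All transformations are invertible. For a nonsingular transformation $R$ of $(W,\nu)$ we put $\omega_k:=d\nu\circ R^k/d\nu$. Two laws are *$\epsilon$-close* if their total variation distance is at most $\epsilon$. To *tilt* a law by a nonnegative function of mean $1$ is to multiply it by this function. We write $B$ for the shift on $U:=[0,1)^{\mathbb Z}$ with the product Lebesgue measure. We refer to [Aa] for the Hopf decomposition, the Hurewicz theorem and the Chacon–Ornstein lemma.

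For a product measure on $X$ we write $\mu_i(1)=\sin^2\vartheta_i$ with $0<\vartheta_i<\pi/2$.

**Lemma 1.1.**

(i) *$T$ is $\mu$-nonsingular if and only if $\sum_i(\vartheta_{i+1}-\vartheta_i)^2<\infty$* [Ka].

(ii) *A Bernoulli shift is either totally dissipative or conservative and ergodic* [SiTh]. *If it is conservative and $\sum_i(\mu_i(0)-1/2)^2=\infty$, then it is of type $III_1$* [Ko], [DaLe].

(iii) *If $R$ is conservative and ergodic, then so is $R\times B$* [FuWe].

The next lemma is our source of conjugacy invariants. Let $P_n\to\infty$ be even integers, let $J_n\ge1$, and put $E_{n,j}:=[jP_n-P_n/2,\,jP_n+P_n/2)$. Denote by $\pi_n^\nu(w)$ the probability vector proportional to
$$\Big(\sum_{k\in E_{n,j}}\omega_k(w)\Big)_{0\le j<J_n}.$$

**Lemma 1.2.** *If $R$ is conservative and ergodic and $\nu'\sim\nu$ are probabilities, then $\|\pi_n^\nu-\pi_n^{\nu'}\|_1\to0$ a.e.*

*Proof.* Let $Z_n$ be the sum of $\omega_k$ over $\bigcup_jE_{n,j}$. It suffices to prove that
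$$\sum_j\Big|\sum_{k\in E_{n,j}}\omega_k\,f\circ R^k\Big|=o(Z_n)\quad\text{a.e.}$$
for $f=d\nu'/d\nu-1$. For any $f\in L^1$ the left side is at most $(\|f\|_1+o(1))Z_n$ by the Hurewicz theorem. By ergodicity, the functions $u-\omega_1\,u\circ R$ with $u$ bounded are dense among the functions of mean zero. So we may assume that $f$ has this form.

The inner sums then telescope. The term at the right end of the last interval is $o(Z_n)$ by the Chacon–Ornstein lemma. It remains to estimate the sum of $\omega_k$ over the left endpoints.

Put $A_r:=\{\sum_{0\le i<r}\omega_i<1/\delta\}$. Let $k$ be the left endpoint of $E_{n,j}$ and let $P_n\ge r$. If $R^kw\notin A_r$, then $\omega_k(w)\le\delta\sum_{i\in E_{n,j}}\omega_i(w)$. Hence the sum in question is at most $(\delta+\nu(A_r)+o(1))Z_n$. Finally, $\nu(A_r)\to0$ by conservativeness. $\square$

By a *system* we mean a standard Borel space $W$ with a Borel automorphism $R$ and a Borel probability, not necessarily quasi-invariant. We write $W\approx_\epsilon W'$ if there is an equivariant Borel bijection between invariant Borel subsets of $W\times U$ and $W'\times U$ whose graph has mass at least $1-\epsilon$ under some coupling of the two product measures. This relation is symmetric, and errors add under composition. Replacing the measure by an $\epsilon$-close one gives $\approx_\epsilon$.

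Let $w\mapsto p_w$ be a Borel map from $W$ to the probabilities on a countable set $E$. The corresponding *decoration* of $W$ is the system $W\times E^{\mathbb Z}$ in which, given $w$, the coordinates $e_k$ are independent with laws $p_{R^kw}$. Thus the new variables are drawn by a rule that does not refer to the position of the origin.

**Lemma 1.3.**

(i) *If $W'$ is a decoration of $W$, then $W\approx_0W'$.*

(ii) *If $W$ and $W'$ are nonsingular and $W\approx_\epsilon W'$ with $\epsilon<1$, then $R\times B$ and $R'\times B$ have conjugate restrictions to invariant sets of positive measure.*

*Proof.* (i) At the site $k$, cut $[0,1)$ into intervals of lengths $p_{R^kw}(e)$. Replace a point by the index of its interval and its relative position in that interval.

(ii) The bijection puts on one space two quasi-invariant measures that are not mutually singular. Their Lebesgue decomposition is invariant. $\square$

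The factor $B$ will be removed by the following lemma. The exchange of $01$ and $10$ inside a marker is taken from Kosloff and Soo [KoSo].

**Lemma 1.4.** *An ergodic Bernoulli shift $T$ of type $III$ is conjugate to $T\times B$.*

*Proof.* No two occurrences of the words $0001011$ and $0001101$ overlap. Let $X'$ be the factor obtained by replacing the second word by the first everywhere. Over $X'$, a point of $X$ is described by independent bits, one for each occurrence.

The bit that exchanges the sites $j,j+1$ has odds $a:b$, where $a=\mu_j(0)\mu_{j+1}(1)$ and $b=\mu_j(1)\mu_{j+1}(0)$. It is present with probability at most $a+b$, and
$$(a+b)\Big(\frac{a-b}{a+b}\Big)^2\le2(\sqrt a-\sqrt b)^2\le2(\vartheta_{j+1}-\vartheta_j)^2.$$
So the squared biases are a.s. summable. By Kakutani's theorem we may make the bits fair without changing the measure class. It follows that $X'$ is of type $III$ too.

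Hence any two subsets of $X'$ of positive measure are related by a bijection that moves points along orbits [HaOs]. Let $A\subset X'$ be the set where a bit is present at $0$. Partition $A$ into sets $A_0,A_1,\dots$ of positive measure. Transport the bits along such bijections $A_0\to A$ and $A_l\to X'$, $l\ge1$. This leaves a fair bit at every occurrence and puts an infinite sequence of fair bits at every site. $\square$

## 2. Additive encodings with a Poisson number of participants

The first lemma is due to Bitansky, Erabelli, Garg and Ishai [BEGI]. We include a short proof, which follows their strategy of amplifying a leaky encoding.

**Lemma 2.1.** *Let $f$ be a function on a product $D_1\times\dots\times D_r$ of finite sets, and let $\epsilon>0$. There are a finite Abelian group $G$ and laws $e_i(t)$ on $G$, $t\in D_i$, with the following properties. For all $t_1,\dots,t_r$, the convolution $e_1(t_1)*\dots*e_r(t_r)$ is $\epsilon$-close to a law that depends only on $f(t_1,\dots,t_r)$. Moreover, a fixed function on $G$ recovers $f(t_1,\dots,t_r)$ from a sample with probability at least $1-\epsilon$.*

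*Proof.* Embed the $D_i$ in independent additive subgroups of a finite field $\mathbb F$. Then $f$ can be regarded as a map $\mathbb F\to\mathbb F$ evaluated at $\sum t_i$. Put $Z:=\mathbb F\times\mathbb F^{\mathbb F}$.

First consider two participants, one holding $t\in\mathbb F$ and the other a map $\psi:\mathbb F\to Z$. Take a very large finite Abelian group $K\supset Z$ and work in $Z\times K^{\mathbb F}$.

- The second participant puts a uniform $z\in Z$ in the first coordinate. In the coordinate $s\in\mathbb F$ he puts $\psi(s)$ if $\psi(s)\ne z$, and a uniform element of $K$ otherwise.
- The first participant puts independent uniform elements of $K$ in the coordinates $s\neq t$, and zero elsewhere.

With probability $1/|Z|$ we have $z=\psi(t)$, and the sum consists of $\psi(t)$ and uniform noise. Otherwise we say that $t$ *leaks*; the conditional law of the sum then depends only on $(t,\psi(t))$. To recover $\psi(t)$, output a $K$-coordinate lying in $Z$ if there is one, and $z$ if not. The probability of error is at most $|\mathbb F||Z|/|K|$.

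Now let participant $1$ draw the random affine map
$$\Psi(t):=\big(t+s,\ (a_j(t+s-j)+f(j-s))_{j\in\mathbb F}\big)\in Z,$$
where $s$ and the $a_j$ are independent and uniform in $\mathbb F$. The coordinate $j=t+s$ equals $f(t)$, and the others are independent and uniform. So $\Psi(t)$ determines $f(t)$, and its law depends only on $f(t)$.

Each participant splits $t_i$ into uniformly random additive shares $t_{i1},\dots,t_{iN}$. Participant $1$ also splits $\Psi(0)$ into uniformly random shares $v_{il}$ and puts $\psi_{il}:=\Psi-\Psi(0)+v_{il}$. Run the two-party scheme independently for all pairs $(t_{il},\psi_{il})$.

The outputs $\psi_{il}(t_{il})$ are uniform subject to having the sum $\Psi(\sum t_i)$, and they are independent of the shares $t_{il}$. If $N$ is large, then with high probability every participant has a share that does not leak. In that case the leaked shares are independent and uniform. It remains to take $K$ large. $\square$

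The next lemma elects one member of a random list. The election hides which other members are of the same kind, even from an observer who can repeat it on every sublist.

**Lemma 2.2.** *Let $\Sigma$ be a finite set and $\epsilon>0$. There are a finite set $\mathcal T$ of* tribes *with a probability on it, a subset $\mathcal T_1\subset\mathcal T$, a number $\Lambda'>0$, and a rule $\ell$ that assigns to each finite list of tribes either one of its indices (the* leader*) or $\varnothing$, such that the following holds for every probability $\rho$ on $\Sigma$.*

*Let $\tau=(\tau_i)$ be a list of Poisson$(\Lambda')$ many independent tribes. Given $\tau$, let $z_i\in\Sigma$ be independent, with law $\rho$ if $\tau_i\in\mathcal T_1$ and uniform otherwise. Put $V:=(\ell(\tau|A))_A$, where $A$ runs over all sets of indices. Then $\ell(\tau)\ne\varnothing$ with probability at least $1-\epsilon$, and $(V,z)$ is $\epsilon$-close to $(V,z^*)$. Here, given $V$, the $z_i^*$ are independent, with law $\rho$ for $i=\ell(\tau)$ and uniform otherwise.*

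*Proof.* Let $\mathcal T=\mathcal T_1\sqcup\mathcal T_2\sqcup\mathcal T_3$. The *size* of a tribe is the number of its occurrences in $\tau$. We arrange that the sizes are independent Poisson variables, with mean $t_l$ on $\mathcal T_l$, and that
$$|\mathcal T_1|=\lfloor e^{t_1}t_1^{-1/2}\rfloor,\qquad|\mathcal T_2|=\lfloor e^{t_2}t_2^{-3/2}\rfloor,\qquad|\mathcal T_3|=\lfloor e^{t_3}t_3^{-1/2}\rfloor.$$
If some tribe is absent from a list, put $\ell:=\varnothing$. Otherwise let $\ell$ be the first index whose tribe lies in $\mathcal T_1\cup\mathcal T_2$ and occurs only once, or $\varnothing$ if there is none.

Choose successively $t_1$, integers $k$ and $K$, and $t_2,t_3$ large. Then with probability at least $1-\epsilon/2$:

- every tribe occurs;
- some tribe of $\mathcal T_1$ has size $1$, and all of them have size at most $k$;
- no tribe of $\mathcal T_2$ has size $1$, and each of the sizes $2,\dots,k$ is taken by at least $K$ tribes of $\mathcal T_2$;
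- at least $K$ indices after the leader belong to tribes of size $1$.

The last item holds because $\mathcal T_3$ has about $\sqrt{t_3}$ tribes of size $1$ and the order of the list is random. On this event the leader belongs to $\mathcal T_1$.

Let $V'$ consist of the sizes of all tribes, the partition of the indices into unnamed blocks of equal tribes, the leader, and the set of blocks of size at least $2$ that belong to $\mathcal T_3$. The above event is determined by $V'$, and on it $V'$ determines $V$. Indeed, $\ell(\tau|A)=\varnothing$ unless $A$ meets every block. If it does, then $\ell(\tau|A)\le\ell(\tau)$, and all one-point blocks before $\ell(\tau)$ belong to $\mathcal T_3$.

Let $I$ be the set of indices $i\ne\ell(\tau)$ with $\tau_i\in\mathcal T_1$. Given $V'$, the blocks of $I$ of a given size $j\ge2$ form a uniformly random subset, of known cardinality, of the blocks of size $j$ outside $\mathcal T_3$. Its one-point blocks form such a subset of the one-point blocks after the leader.

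Hence two conditionally independent copies $I,I'$ meet with probability at most $|\mathcal T_1|^2/K$. The $\chi^2$-divergence of the conditional law of $z$ from that of $z^*$ therefore equals
$$\mathbb E\Big(|\Sigma|\sum_{a\in\Sigma}\rho(a)^2\Big)^{|I\cap I'|}-1\le|\Sigma|^{k|\mathcal T_1|}\,|\mathcal T_1|^2/K.$$
This is small for large $K$. $\square$

From now on $\epsilon_n:=\epsilon2^{-n}$, where $\epsilon$ is a small absolute constant. All constants implicit in $O(\cdot)$ are absolute. We fix finite groups $H_0,H_1,\dots$.

**Proposition 2.3.** *For each $n\ge1$ there exist:*

- *a finite set $\Theta_n$ of* types *and, for every map $\varphi:H_n\to H_{n-1}$, a probability $\lambda_{n,\varphi}$ on $\Theta_n$;*
- *numbers $\Lambda_n,r_n$ such that a Poisson$(\Lambda_n)$ variable lies in $[1,r_n]$ with probability at least $1-\epsilon_n$;*
- *symmetric functions $\zeta(\xi)$, $u(\xi)\in H_n$, $\sigma(\xi)\in H_{n-1}$ of a list $\xi$ of at most $r_n$ types, where $\zeta(\xi)$ determines the length of $\xi$, and a law $\nu_n$ on the values of $\zeta$;*
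- *an integer $q_n$, a map $d_n:\mathbb Z/q_n\to H_n$, and laws $\alpha_n(\tau)$, $\beta_n(\tau')$, $\psi_n(\zeta,\zeta',\gamma)$ on $\mathbb Z/q_n$, where $\tau\in\Theta_n$, $\tau'\in\Theta_{n+1}$ and $\gamma\in H_n$,*

*with the properties below. Call a* cloud of level $n$ *a list of independent types with law $\lambda_{n,\varphi}$ whose length is Poisson$(\Lambda_n)$ conditioned to lie in $[1,r_n]$.*

(i) *For such a cloud, $(\zeta(\xi),u(\xi),\sigma(\xi))$ is $O(\epsilon_n)$-close to $(\zeta,u,\varphi(u))$, where $\zeta$ has law $\nu_n$ and $u$ is uniform and independent of $\zeta$. The length has the same law in both cases.*

(ii) *Let $\xi,\xi'$ be independent clouds of levels $n$ and $n+1$, for arbitrary maps $\varphi,\varphi'$, and put $\gamma:=\sigma(\xi')^{-1}u(\xi)$. Let $M$ be the sum of conditionally independent* messages *with laws $\alpha_n(\tau)$, $\tau\in\xi$, and $\beta_n(\tau')$, $\tau'\in\xi'$. Then the conditional law of $M$ given $(\xi,\xi')$ is at mean distance $O(\epsilon_n)$ from $\psi_n(\zeta(\xi),\zeta(\xi'),\gamma)$. Moreover, $d_n(M)=\gamma$ with probability $1-O(\epsilon_n)$.*

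Note that only $\lambda_{n,\varphi}$ depends on $\varphi$.

*Proof.* Apply Lemma 2.2 to $\Sigma=H_n\times H_{n-1}$ and $\epsilon_n$. Take $N$ large, let $t>1$ solve $Nte^{-t}=\Lambda'$, and put $\Lambda_n:=Nt$. Choose $r_n$ and then an integer $N'$ large. A type consists of:

- an *address* $(i,c)$, uniform in $\{1,\dots,N\}\times\{1,\dots,N'\}$, whose first coordinate is called the *slot*;
- an independent tribe;
- an element of $\Sigma$ drawn as in Lemma 2.2, with $\rho$ the uniform law on the graph of $\varphi$.

A member of a list is *single* if it is alone in its slot. We order the singles by their slots. In a cloud their number is $O(\epsilon_n)$-close to Poisson$(\Lambda')$, while the expected number of empty slots is only about $Ne^{-t}=\Lambda'/t$. So with probability $1-O(\epsilon_n)$ a cloud is *regular*: no slot is empty, no address is repeated, and the list of singles has a leader.

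For a regular list, let $(u_i,\sigma_i)\in\Sigma$ be the elements held by the singles, and let $(u,\sigma)$ be that of the leader. Let $\zeta$ consist of the set of addresses, the array $V$ of the list of singles, and all the ratios $u^{-1}u_i$ and $\sigma_i^{-1}\sigma$. For other lists let $\zeta$ be the length and $u=\sigma=1$. Let $\nu_n$ be the law of $\zeta$ when $\rho$ is uniform on $\Sigma$. If the non-leaders hold independent uniform elements, the ratios are uniform and independent of $(u,\sigma)$. Hence (i) follows from Lemma 2.2.

To prove (ii), consider all pairs $(A,A')$ of nonempty sets of addresses of levels $n$ and $n+1$, each set having its addresses in distinct slots. For every pair take an encoding from Lemma 2.1 whose participants are these addresses. The inputs are the tribes and the elements of $\Sigma$. The output consists of the leader of $A$, the leader of $A'$ and the matrix $(\sigma_j^{-1}u_i)_{i\in A,j\in A'}$. Let the errors of all these encodings sum to at most $\epsilon_n$.

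Let $G$ be the product of all their groups and of one copy of $\mathbb Z/2$ for each address. A member with address $(i,c)$ puts $1$ in the copy of $\mathbb Z/2$ of its address. Independently for each pair $(A,A')$, it contributes:

- its encoding, if the pair contains $(i,c)$;
- a uniform element, if the pair contains another address in its slot;
- zero otherwise.

Suppose that both lists are regular. Then the component $(A,A')$ of the sum is uniform unless $A$ and $A'$ consist of addresses of singles. In that case it is a complete encoding. So, up to $\epsilon_n$, the law of the sum depends only on the addresses, the two arrays $V$, and the elements
$$\sigma_j^{-1}u_i=\big(\sigma_j^{-1}\sigma(\xi')\big)\,\gamma\,\big(u(\xi)^{-1}u_i\big).$$
All of these are determined by $(\zeta(\xi),\zeta(\xi'),\gamma)$. Conversely, the sum shows the addresses of the singles, and the component formed by all the singles yields $\gamma$.

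It remains to make the group cyclic. Write $G=\prod_{i\le d}\mathbb Z/n_i$. Replace each message $(a_i)$, $0\le a_i<n_i$, by the integer vector $(a_i+n_ib_i)$, where the $b_i$ are independent and uniform on a long interval. The new sum determines the old one. Up to $\epsilon_n$, its conditional law depends only on the old sum and the number of terms. Finally, apply a homomorphism $\mathbb Z^d\to\mathbb Z/q_n$ that is injective on the finite set of possible sums. $\square$

## 3. A family of Bernoulli shifts

To every sequence $\varphi=(\varphi_n)$ of maps $\varphi_n:H_n\to H_{n-1}$ we assign a product measure $\mu^\varphi$.

Fix integers $K_n\ge(r_n+r_{n+1})/\epsilon_n$. An *$n$-value with residue* $t\in\{1,\dots,q_n\}$ is a random variable which equals $2^{t+q_ni}$ with probability $2^{-t-q_ni}/K_n$ for $0\le i<K_n$, and is $0$ otherwise. Its mean is $1$. When its law is tilted by the value itself, $i$ becomes uniform. Therefore:

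**(3-1)** If $\eta$ is a product of $r\le r_n+r_{n+1}$ independent $n$-values, then up to $\epsilon_n$ the law of $\eta$ tilted by $\eta$ depends only on $r$ and on the sum of the residues mod $q_n$.

Next fix large multiples $J_n$ of $q_n$, and then scales
$$C_1\ll Q_1\ll D_1\ll\delta_1^{-1}\ll L_1\ll C_2\ll Q_2\ll\cdots.$$
We put $P_n:=3C_n$ and take $C_n$ even and $D_n$ divisible by $P_n$. The proofs below impose finitely many lower bounds on each scale, in terms of the earlier scales and of the data already chosen. There are only finitely many possibilities for each $\varphi_n$, so we take the scales independent of $\varphi$.

An *$n$-comb* is a translate of $[0,C_n)+P_n\mathbb Z$, and its intervals are its *teeth*. To *load* consecutive teeth with a message $m\in\mathbb Z/q_n$, we choose a uniform *phase* $b\in\mathbb Z/q_n$ and give the $j$-th tooth an $n$-value with residue $jm+b$, independently for different $j$.

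A *particle of level $n$* is the following random object.

- It has a type $\tau$ with law $\lambda_{n,\varphi_n}$.
- It has an *upper comb*. This is a uniformly random $n$-comb, loaded with one message of law $\alpha_n(\tau)$.
- If $n>1$, it has a uniformly random partition of $\mathbb Z$ into *segments* of length $D_{n-1}$. Its *lower comb* is the $(n-1)$-comb with a tooth at the start of every segment. The teeth in each segment are loaded with a separate message of law $\beta_{n-1}(\tau)$.

All these choices are independent given $\tau$. The positions of the upper comb and of the segments are the *offsets* of the particle.

Let $w^+(k)$ be three times the value of the upper tooth containing $k$, or $0$ if there is none. Define $w^-(k)$ in the same way from the lower comb, with $w^-:=1$ for $n=1$. The *weight* $w:=w^+w^-$ has mean $1$ and is bounded by a number $w_n^*$ that does not depend on the scales.

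The *state* of a particle at $k$ records its type, the position of $k$ in the current periods and segment, and the messages, residues and values of the current periods. The states form a stationary process with finitely many values, and the weight is a function of the state.

Let $I_n:=[10Q_n,\,12Q_n+L_n)$. By concatenating long independent samples of the reversed process, we find states $z_i$, $i\in I_n$, depending only on $\varphi_n$, such that:

**(3-2)** For $y$ uniform in $[12Q_n,\,10Q_n+L_n)$, the distance between the law of $(z_{y-k})_{|k|\le2Q_n}$ and that of a particle restricted to $[-2Q_n,2Q_n]$ tends to $0$ as $L_n\to\infty$.

The interval $I_n$ consists of the *core* $[11Q_n,\,11Q_n+L_n)$ and two *ramps* of length $Q_n$. On the *active part* $[13Q_n,\,10Q_n+L_n)$ of the core we set
$$\mu_i^\varphi(1):=\frac{\Lambda_n}{L_n}\big(w(z_i)+\delta_n\big).$$
On the rest of the core $\mu^\varphi_i(1):=\Lambda_n\delta_n/L_n$. On the ramps $\vartheta_i$ interpolates linearly between its value at the ends of the core and $\pi/4$. Outside $\bigcup_nI_n$ the coins are fair.

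The weight $w(z_i)$ changes $O(L_n/C_{n-1})$ times in the core, where $C_0:=C_1$. Hence
$$\sum_{\text{ramps of }I_n}(\vartheta_{i+1}-\vartheta_i)^2=O\Big(\frac1{Q_n}\Big),\qquad\sum_{\text{core of }I_n}(\vartheta_{i+1}-\vartheta_i)^2=O\Big(\frac{\Lambda_nw_n^*}{C_{n-1}}\Big).\tag{3-3}$$
By Lemma 1.1(i), $(X,\mu^\varphi,T)$ is a Bernoulli shift.

We now describe, equivariantly, the places where a point $x$ looks like a core. A *gap* of $x$ is an interval $[a,a']$ whose ends are consecutive elements of $\{i:x_i=x_{i+1}=1\}$. It has *level $n$* if $L_n<a'-a\le L_n+2Q_n$. Its *body* is then $[a+2Q_n,\,a+L_n)$, and its *range* is $[a-12Q_n,\,a-8Q_n]$. One should think of the range as the set of possible positions of the origin.

The gap is *admissible* if $x$ vanishes at the two sites adjacent to the body and has between $1$ and $r_n$ ones in the body. The set of these ones is its *content*. At each point $y$ of the content we *read* the word $(z_{y-k})$, where $k$ runs over the range. The type of this word is that of its central state.

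A *vertex* of level $n$ is an admissible gap of level $n$ such that no other gap of a level $l\ge n$ lies within distance $2Q_l$ of it. We may replace the content of a vertex by any subset of the body of the same size with no two neighbours. This changes neither the gaps nor the vertices.

**Lemma 3.1.** *With $\mu^\varphi$-probability $1-O(\epsilon_n)$ there is a vertex $v_n$ of level $n$ whose ends lie in the two ramps of $I_n$. The size of its content is $O(\epsilon_n)$-close to Poisson$(\Lambda_n)$. Its range contains $[-Q_n,Q_n]$ and lies in $[-3Q_n,3Q_n]$. On the event $\mathcal E$ that all the $v_n$ exist, no other vertex meets $\bigcup_nI_n$.*

*Proof.* With high probability both ramps contain the word $11$ and no occurrence of it meets the core. The claim on the size follows from the Poisson approximation, because the average of $w(z_i)$ is close to $1$.

Another gap of level $n$ within distance $2Q_n$ would contain $[6Q_n,7Q_n]$ or $L_n+[15Q_n,16Q_n]$. A gap of level $l>n$ within distance $2Q_l$ would contain one of the intervals $\pm[4Q_l,5Q_l]$. The coins on these intervals are fair, so these events have probability exponentially small in $Q_n$ or $Q_l$.

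Finally, another vertex meeting $I_n$ would lie within distance $Q_n$ of $v_n$. Then one of the two would not be a vertex. $\square$

**Lemma 3.2.** *For each $r\le r_n$ there is a coupling of a uniformly random content of size $r$ with a list of $r$ independent particles, restricted to the range, which has the following property.*

*Condition $\mu^\varphi$ on $v_n$, on the coordinates outside its body, and on the size $r$. Attach a list to the content by means of the conditional law in the coupling. Then the pair is $O(\epsilon_n)$-close to the coupling tilted by the product of the weights $w(0)$ of the particles. With probability $1-O(\epsilon_n)$ the list is an ordering of the words read from the content.*

*Proof.* A uniform content, taken in random order, is close to $r$ independent uniform points of the body. By (3-2) there is a coupling in which the words differ from the list with probability tending to $0$ as $L_n\to\infty$.

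Under $\mu^\varphi$ the content has density proportional to $\prod_y\mu_y(1)/\mu_y(0)$. After multiplication by $(L_n/\Lambda_n)^r$, this product is bounded independently of $L_n$. It equals $\prod_y(w(z_y)+\delta_n)+o(1)$ when the content lies in the active part, which has probability tending to $1$. Since $z_y$ is the state at $0$ of the word read at $y$, it remains to take $\delta_n$ small and $L_n$ large. $\square$

## 4. Models for the shifts

The *skeleton* of $x$ is obtained by erasing the content of every vertex $v$ and keeping its size $r(v)$. A *frame* is a skeleton together with offsets for $r(v)$ particles at every vertex $v$.

In a frame, a vertex $p$ of level $n+1$ is the *parent* of a vertex $v$ of level $n$ if the range of $v$ lies in the range of $p$ and in a single segment of each particle of $p$. Distinct ranges of level $n$ are more than $D_n$ apart. So a vertex has at most one parent, and different children of $p$ use different segments.

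Suppose that $v$ has a parent $p$. Intersect the upper combs of $v$ and the lower combs of $p$. The result is either empty or an interval plus $P_n\mathbb Z$. We call its components inside the range of $v$ the *common teeth* of $v$ and number them $0,1,\dots$ from the left.

Let $\mathbf 1$ be the sequence of constant maps $\varphi_n\equiv1$. We define a random frame as follows. The skeleton has its law under $\mu^{\mathbf 1}$ conditioned on $\mathcal E$. The offsets are independent and uniform, except that the combs of each $v_n$ are conditioned to contain $0$. Finally we condition on the event that $v_{n+1}$ is the parent of $v_n$ for every $n$. This event has probability $1-O(\epsilon)$, since $D_n\gg r_{n+1}Q_n$.

The system $\mathcal M_\varphi$ consists of this frame and the variables below, with $\mathbb Z$ acting by translations. At each stage the new variables are conditionally independent.

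(a) Each vertex $v$ of level $n$ gets a variable $\zeta_v$ with law $\nu_n$ conditioned on the length $r(v)$, and a uniform $u_v\in H_n$. We put
$$\gamma_v:=\varphi_{n+1}(u_p)^{-1}u_v\ \text{ if $v$ has a parent $p$},\qquad\gamma_v:=u_v\ \text{ otherwise}.\tag{4-1}$$

(b) Each $v$ with a parent $p$ gets $M_v$ with law $\psi_n(\zeta_v,\zeta_p,\gamma_v)$, and a uniform $b_v\in\mathbb Z/q_n$.

(c) The $j$-th common tooth of such a $v$ gets $\eta_{v,j}$. It is distributed as a product of $r(v)+r(p)$ independent $n$-values with residues $jM_v+b_v,0,\dots,0$. For the common tooth of $v_n$ that contains $0$, this law is tilted by $\eta_{v,j}$.

Thus $\varphi$ enters the model only through (4-1).

**Proposition 4.1.** *$(X,\mu^\varphi,T)\approx_{O(\epsilon)}\mathcal M_\varphi$. Moreover, in the corresponding coupling, with probability $1-O(\epsilon)$ we have $u_{v_n}=u(\xi_n)$ for all $n$, where $\xi_n$ is the list of types read from $v_n$.*

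*Proof.* We pass from one system to the other in a bounded number of moves. Each move adds a decoration, removes one, or changes the measure by $O(\epsilon)$. Variables belonging to a vertex are placed at its left end.

*Step 1: from contents to particles.* Couple $\mu^\varphi$ and $\mu^{\mathbf 1}$ so that they agree off the active parts and, with probability $1-O(\epsilon)$, have equally many ones in every active part. When both points lie in $\mathcal E$, their skeletons then coincide. So we may give the skeleton the law it has in the model.

Given a skeleton in $\mathcal E$, the contents are independent. By Lemma 3.1 they are uniform, except for those of the $v_n$. Decorate every vertex with a list of particles using the couplings of Lemma 3.2. At a cost $O(\epsilon)$, replace the joint law at each $v_n$ by the tilted coupling. The tilt depends only on the list. So the contents are now a decoration of the skeleton and the lists, and we remove them.

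Tilting a particle by $w(0)$ conditions its combs to contain $0$ and tilts the values of its teeth at $0$. It does not affect types, messages or phases. After a further change of size $O(\epsilon)$, the frame has the law prescribed in the model.

The sequence $(r(v_n))$ is $O(\epsilon)$-close to the sequence of lengths of independent clouds. We may therefore use Proposition 2.3 to estimate the errors at the vertices $v_n$.

*Step 2: the variables* (a) *and* (b). Let $\xi_v$ be the list of types at $v$. Decorate $v$ with $(\zeta_v,u_v)$ having the law (a), in such a way that $(\zeta_v,u_v,\varphi_n(u_v))$ is maximally coupled with $(\zeta,u,\sigma)(\xi_v)$.

Let $v$ have a parent $p$. The *messages of the link* $(v,p)$ are the upper messages of $v$ and the lower messages of $p$ in the segments containing the range of $v$. Different links have disjoint sets of messages. Let $M_v'$ be their sum.

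Decorate $v$ with $M_v$ so that, given all the types and the variables (a), it has the law (b) and is maximally coupled with $M'_v$. Let $b_v$ be the sum of the residues at the common tooth $0$, or a new uniform variable if there are no common teeth. It is uniform and independent of the types and messages. By Proposition 2.3, with probability $1-O(\epsilon)$ we have $u_{v_n}=u(\xi_{v_n})$ and $M_{v_n}=M'_{v_n}$ for all $n$.

*Step 3: the variables* (c). Let $\eta'_{v,j}$ be the product of the $r(v)+r(p)$ values at the $j$-th common tooth of $v$. Their residues add up to $jM_v'+b_v$. No value is used in two common teeth. The only tilted values are those in the common teeth of the $v_n$ at $0$, and each such group is tilted by its product $\eta'$.

Decorate every common tooth with $\eta$, using a maximal coupling of the *untilted* laws of $\eta'$ and $\eta$. For such a coupling
$$\mathbb E|\eta-\eta'|\le\sum_ss\,\big|\mathbb P(\eta=s)-\mathbb P(\eta'=s)\big|.$$
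The right side is twice the distance between the tilted laws. By (3-1) it is $O(\epsilon_n)$ when $M_v=M_v'$. So at a total cost $O(\epsilon)$ we may replace each tilt by $\eta'$ with the tilt by $\eta$. Now the variables $\eta$ have exactly the law (c).

*Step 4: removing the particles.* We remove three decorations in turn.

First we remove the values. The tilts now depend only on the $\eta$'s. So, given all other variables, the groups of values at the common teeth and the unused values are independent, with their untilted conditional laws.

Next we remove the messages and phases. The law of the $\eta$'s depends on them only through the pairs $(M_v,b_v)$. So the groups belonging to different links, and the unused messages and phases, are conditionally independent, with laws that do not refer to the origin.

Finally we remove the types. Given the variables (a), the variables (b) and (c) are independent of the types. So the lists $\xi_v$ are conditionally independent, with laws determined by $(\zeta_v,u_v)$.

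What remains is $\mathcal M_\varphi$. The last claim follows from Lemma 3.2 and Step 2. $\square$

## 5. The base shift and its cocycle

Let $\Gamma$ be a countably infinite amenable group, exhausted by finite sets $\Gamma_1\subset\Gamma_2\subset\cdots$. Let $F_n\ni1$ be finite subsets of $\Gamma$ such that
$$|\gamma F_n\triangle F_n|\le\epsilon_n|F_n|\quad\text{for all }\gamma\in\Gamma_nF_1\cdots F_{n-1}.\tag{5-1}$$
From now on $H_n$ is the group of permutations of $F_n$, and $H_0$ is trivial. In this section $\mu:=\mu^{\mathbf 1}$.

Suppose that $x$ has an admissible gap of level $n$ whose range contains $0$, and let $\xi$ be the list of types read from it. We define the *label* $g_n(x):=u(\xi)(1)\in F_n$. If there is no such gap, then $g_n(x):=1$.

The label $g_n$ depends only on the coordinates in $[8Q_n,2L_n]$, so the labels are independent. By Lemma 3.2 and Proposition 2.3(i), $g_n$ is $O(\epsilon_n)$-close to uniform on $F_n$. By Lemma 3.1, with probability $1-O(\epsilon_n)$,
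$$g_l(T^kx)=g_l(x)\quad\text{for all }l\ge n\text{ and }|k|\le Q_n.\tag{5-2}$$
Put $G_n:=g_1\cdots g_n$. Then the eventually constant limit
$$c_k(x):=\lim_nG_n(T^kx)G_n(x)^{-1}$$
defines a cocycle with values in $\Gamma$. We write $c:=c_1$.

We now show that the labels can be read from the vectors $\pi_n:=\pi_n^\mu$ of Lemma 1.2. For a probability vector $\pi$ and $t\in\mathbb Z/q_n$, put
$$\Phi_t(\pi):=\Big|\sum_{j:\pi(j)>0}\pi(j)\,e\Big(\frac{\log_2\pi(j)-tj}{q_n}\Big)\Big|,$$
where $e(\cdot)$ is the standard character of $\mathbb R/\mathbb Z$. Differentiating $s\mapsto s\,e(q_n^{-1}\log_2s)$ shows that $\Phi_t$ is $10$-Lipschitz for the $\ell^1$-norm.

**Lemma 5.1.** *With probability $1-O(\epsilon_n)$ the following hold.*

(i) *There is $M\in\mathbb Z/q_n$ such that $g_n(x)=d_n(M)(1)$, $\ \Phi_M(\pi_n(x))>0.9$, and $\Phi_t(\pi_n(x))<0.1$ for all $t\ne M$.*

(ii) *$\sum\{\omega_k(x):|k|\le P_n,\ c_k(x)=1\}\ge n$.*

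*Proof.* Put $N:=J_nP_n$. Below, $o(1)$ is uniform in $|k|\le N$ and is made as small as we wish by the choice of $Q_n$ and the later scales. We discard a bounded number of events of probability $O(\epsilon_n)$.

By Lemma 3.2 we may assume that the words read from $v_n$ and $v_{n+1}$ come from two independent clouds of particles tilted by $w(0)$, independent of the coordinates up to $9Q_n$. We may also assume that $[-N,N]$ lies in one upper tooth and in one segment of each particle of level $n+1$.

Let $M$ be the sum of the upper messages of level $n$ and the lower messages of level $n+1$ at $0$. Since $\varphi_{n+1}\equiv1$, Proposition 2.3 gives $g_n(x)=d_n(M)(1)$.

*Claim A.* Let $f(x):=\prod2\mu_i(x_i)$, with the product over $I_1\cup\dots\cup I_{n-1}$. Put
$$A(k):=f(T^kx)\prod_{\text{level }n}w^-(k),\qquad A'(k):=\prod_{\text{level }n}w^+(k)\prod_{\text{level }n+1}w^-(k).$$
Then, for $|k|\le N$,
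$$\omega_k(x)=\frac{A(k)A'(k)+o(1)}{A(0)A'(0)}.$$

To see this, split the product $\omega_k(x)=\prod_i\mu_{i-k}(x_i)/\mu_i(x_i)$ into three parts. The sites $i\le9Q_n$ give $f(T^kx)/f(x)$.

Next consider the sites within distance $Q_n/2$ of the active parts of $I_n$ and $I_{n+1}$. The product of $\mu_{i-k}(0)/\mu_i(0)$ over them is $1$, because the marginals are constant around each active part. What is left is the product, over the ones $y$, of the ratios of the odds at $y-k$ and at $y$. We may assume that these ones lie in the active parts, at distance more than $N$ from their ends. So this product is $\prod w(k)/\prod w(0)+o(1)$, taken over the particles of both levels. The factors $w^+$ of level $n+1$ cancel.

Let $\omega'_k$ be the product over the remaining sites. Then $\int(\sqrt{\omega_k'}-1)^2d\mu$ is at most $\sum(\vartheta_{i-k}-\vartheta_i)^2$ over these sites. This is at most $N^2$ times the sum of the terms (3-3) for the ramps of levels $\ge n$ and the cores of levels $\ge n+2$. By Chebyshev's inequality, $\omega_k'=1+o(1)$ for all $|k|\le N$ with high probability. The claim follows.

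The function $A'$ vanishes on $[-N,N]$ outside the intervals $t_j:=t_0+jP_n$, where $t_0$ is the common tooth at $0$. We have $t_j\subset E_{n,j}$. On $t_j$, the function $A'$ is a fixed power of $3$ times a product $\eta_j$ of values. If $\eta_j\ne0$, then $\log_2\eta_j\equiv jM+b\pmod{q_n}$, with $b$ independent of $j$. The origin is uniformly placed in a tooth of each comb, so we may assume that $|t_0|\ge\epsilon_nC_n/(r_n+r_{n+1})$.

*Claim B.* Let $\mathbf g$ be a value of $(g_1,\dots,g_{n-1})$, and let $\chi$ be the indicator of the set where it is taken. As $C_n\to\infty$, the average of $A(k)\chi(T^kx)$ over each $t_j$ approaches $\kappa_0\int\chi\,d\mu$ in probability. Here $\kappa_0$ does not depend on $j$ and is bounded below independently of $C_n$.

This is trivial for $n=1$. For $n>1$, condition on the offsets and the types. The variables $A(k)\chi(T^kx)$ are then bounded and finitely dependent, with bounds independent of $C_n$. For all but boundedly many $k$, the coordinates involved are fair and the values involved are untilted. The mean is then $\int\chi\,d\mu$ times a nonnegative $P_{n-1}$-periodic function of $k$ which is at least $1$ at $0$. Chebyshev's inequality proves the claim.

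By Claims A and B, $\pi_n(x)$ is within $0.005$ in $\ell^1$ of the probability vector $\pi^*$ proportional to $(\eta_j)_{0\le j<J_n}$. We have
$$\Phi_t(\pi^*)=\Big|\sum_j\eta_j\,e\big((M-t)j/q_n\big)\Big|\Big/\sum_j\eta_j.$$
Given the messages and phases, the $\eta_j$ are independent, bounded independently of $J_n$, and of mean $1$ for $j\ne0$. Hence $\Phi_M(\pi^*)=1$ and, for large $J_n$, with high probability $\Phi_t(\pi^*)<0.01$ for all $t\ne M$. This proves (i).

If $k\in t_0$ and $T^kx$ has the same first $n-1$ labels as $x$, then $c_k(x)=1$ by (5-2). By the two claims, the sum of $\omega_k(x)$ over such $k$ is at least $|t_0|$ times a positive number independent of $C_n$. This proves (ii). $\square$

**Proposition 5.2.** *The transformation $T_c(x,\gamma):=(Tx,c(x)\gamma)$ of $X\times\Gamma$ is conservative and ergodic.*

*Proof.* By Lemma 5.1(ii), $\sum_k\omega_k1_{\{c_k=1\}}=\infty$ a.e. So $T_c$ is conservative.

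We first use a standard argument for natural extensions (cf. [SiTh]). Give $\Gamma$ a probability of full support, and let $\mathfrak F$ be generated by $\gamma$ and the $x_i$, $i\ge1$. Both $c$ and the Radon–Nikodym derivative of $T_c$ are $\mathfrak F$-measurable. Consider the Hurewicz averages of a bounded function of $\gamma$ and finitely many $x_i$. All but finitely many of their terms are $\mathfrak F$-measurable, and hence so is their limit. Thus every bounded invariant function $F$ is $\mathfrak F$-measurable.

Put $\Psi_n(x,\gamma):=F(x,G_n(x)\gamma)$ and $k:=Q_{n+1}$. By (5-2) and invariance, with probability tending to $1$,
$$F(x,\gamma)=\Psi_n\big(T^kx,\ G_n(x)^{-1}\gamma\big).$$
Here $\Psi_n(T^kx,\cdot)$ depends on the coordinates beyond $k$, $g_n$ depends on those in $(Q_n,k]$, and $G_{n-1}$ depends on those in $[1,Q_n]$. By (5-1), given $G_{n-1}$, the element $\gamma^{-1}G_{n-1}g_n$ is nearly uniform on $F_n$ for large $n$. Hence
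$$\mathbb E\big(F(\cdot,\gamma)\mid x_1,\dots,x_{Q_n}\big)=\frac1{|F_n|}\sum_{g\in F_n}\int\Psi_n(T^kx,g^{-1})\,d\mu(x)+o(1)$$
in $L^1$. The main term on the right is a constant independent of $\gamma$, while the left side tends to $F(\cdot,\gamma)$. So $F$ is constant. $\square$

Let $R:=T\times B$ act on $W:=X\times U$. By Lemma 1.1(iii), $c$ is also an ergodic cocycle of $R$. For an ergodic probability preserving action of $\Gamma$ on $(Y,\kappa)$, put
$$R_\kappa(w,y):=(Rw,c(w)y).$$
This transformation is conservative. It is also ergodic, because an invariant function $F$ gives, for a.e. $y$, the invariant function $F(w,\gamma y)$ on $W\times\Gamma$.

**Proposition 5.3.** *Every conjugacy $\theta$ from $R_\kappa$ to $R_{\kappa'}$ induces an isomorphism $V_\theta$ of the $\Gamma$-actions on $(Y,\kappa)$ and $(Y',\kappa')$. The assignment $\theta\mapsto V_\theta$ respects composition and sends $\mathrm{Id}\times V$ to $V$.*

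*Proof.* Both skew products have the Radon–Nikodym cocycle of $T$. By Lemma 1.2, $\|\pi_n(z)-\pi_n(\theta z)\|_1\to0$ for a.e. $z\in W\times Y$. By Lemma 5.1(i), the Borel–Cantelli lemma and the Lipschitz property of $\Phi_t$, it follows that $g_n(\theta z)=g_n(z)$ for all large $n$. So we can define
$$h_\theta(z):=\lim_nG_n(z)G_n(\theta z)^{-1},\qquad F(z):=h_\theta(z)\,y'(\theta z),$$
where $y'$ is the fibre coordinate. Then $F(R_\kappa z)=c(z)F(z)$.

Therefore $(w,\gamma)\mapsto\gamma^{-1}F(w,\gamma y)$ is an invariant function on $W\times\Gamma$ for a.e. $y$. By ergodicity it equals some $V_\theta(y)$. Thus $V_\theta$ is equivariant and
$$y'(\theta z)=h_\theta(z)^{-1}V_\theta(y)\quad\text{for }z=(w,y).$$
This formula shows that the invariant measure $\kappa\circ V_\theta^{-1}$ is absolutely continuous with respect to $\kappa'$. Hence the two measures are equal.

Since $h_{\theta\theta'}=h_{\theta'}\cdot(h_\theta\circ\theta')$, the formula also gives $V_{\theta\theta'}=V_\theta V_{\theta'}$. Clearly $V_{\mathrm{Id}\times V}=V$. In particular, $V_\theta$ is invertible. $\square$

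## 6. Realization of skew products and the conjugacy problem

**Theorem 6.1.** *Let a countably infinite amenable group $\Gamma$ act by homeomorphisms on a Cantor set $Y$, and let $\mathcal K$ be a weak$^*$ compact set of ergodic invariant probabilities. There are conservative Bernoulli shifts of type $III_1$, namely $(X,\mu,T)$ and $(X,\mu^\kappa,T)$ for $\kappa\in\mathcal K$, and an ergodic $\Gamma$-valued cocycle of $(X,\mu,T)$, such that $\kappa\mapsto\mu^\kappa$ is Borel and the following hold.*

(i) *$(X,\mu^\kappa,T)$ is conjugate to the skew product of $(X,\mu,T)$ with $(Y,\kappa)$ by this cocycle.*

(ii) *$(X,\mu^\kappa,T)$ and $(X,\mu^{\kappa'},T)$ are conjugate if and only if the $\Gamma$-actions on $(Y,\kappa)$ and $(Y,\kappa')$ are isomorphic.*

(iii) *There is a split epimorphism from the centralizer of $(X,\mu^\kappa,T)$ onto the centralizer of the $\Gamma$-action on $(Y,\kappa)$.*

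*Proof.* We choose alternately clopen partitions $\mathcal P_n$ of $Y$ and the sets $F_n$, starting with any $\mathcal P_1$. Given $\mathcal P_n$, take $F_n\ni1$ satisfying (5-1), $|F_n|\ge|\mathcal P_n|/\epsilon_n$ and
$$\sum_{a\in\mathcal P_n}\int\Big|\frac1{|F_n|}\sum_{g\in F_n}1_a(gy)-\kappa(a)\Big|\,d\kappa(y)\le\epsilon_n\quad\text{for all }\kappa\in\mathcal K.\tag{6-1}$$
Every sufficiently left invariant set satisfies (6-1). Indeed, the left side is continuous in $\kappa$. By the mean ergodic theorem and compactness, there are finitely many sets $F'$ such that each $\kappa$ satisfies (6-1) with one of them and with $\epsilon_n/2$. An average over a sufficiently invariant set is uniformly close to an average of translates of the $F'$-average.

Then take $\mathcal P_{n+1}$ so fine that it refines $g^{-1}\mathcal P_n$ for all $g\in F_n$, and that $\gamma\mathcal P_{n+1}$ has mesh at most $1/n$ for all $\gamma\in F_1\cdots F_n$. None of these choices depends on $\kappa$. We apply Sections 2–5 with these sets $F_n$.

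Now fix $\kappa\in\mathcal K$. Choose maps $p_n:F_n\to\mathcal P_n$ that send the uniform law to a law $\epsilon_n$-close to $\kappa|\mathcal P_n$. For $u\in H_n$ put $s(u):=p_n(u(1))$. For $a\in\mathcal P_{n+1}$, let $\chi_a\in H_n$ be a permutation that maximizes the number of $g\in F_n$ with $ga\subset p_n(\chi_a(g))$. We define
$$\varphi_{n+1}(u):=\chi_{s(u)},\qquad\mu^\kappa:=\mu^\varphi.$$
Taking the first admissible option in each of these finite choices makes $\kappa\mapsto\mu^\kappa$ Borel.

In the models, let $g_n:=\gamma_v(1)$ if there is a vertex $v$ of level $n$ whose range contains $0$, and $g_n:=1$ otherwise. Define $G_n$ and a cocycle from these labels as before. Let $\mathcal M_{\mathbf 1}\ltimes Y$ be the corresponding skew product, with the product measure.

*Claim A.* $\mathcal M_\varphi\approx_0\mathcal M_{\mathbf 1}\ltimes Y$.

Fix a frame. The change of variables (4-1) is triangular. So the $\gamma_v$ of levels less than $n$ are independent, uniform, and independent of the $u_v$ of levels at least $n$. Hence replacing every $u_v$ by $\gamma_v$ is a measure preserving equivariant map $\mathcal M_\varphi\to\mathcal M_{\mathbf 1}$.

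Put $s_n:=s(u_{v_n})$. By (4-1), $s_n=p_n(\chi_{s_{n+1}}(g_n))$, where $g_n$ is uniform and independent of $s_{n+1}$. For a fixed $a$, the proportion of $g$ with $ga\not\subset p_n(\chi_a(g))$ is the distance between the distribution of $p_n$ and that of the atom containing $ga$. By (6-1),
$$g_ns_{n+1}\subset s_n\tag{6-2}$$
with probability $1-O(\epsilon_n)$.

Restrict to the invariant conull set on which, for all large $n$, the origin lies in the range of a vertex of level $n$ that has a parent and satisfies (6-2), and the same is true for every translate. On this set the sets $G_{n-1}s_n$ eventually decrease to a point $y\in Y$. Translation multiplies $y$ by the cocycle. We thus obtain an equivariant Borel map $\mathcal M_\varphi\to\mathcal M_{\mathbf 1}\ltimes Y$.

This map is injective. Indeed, $y$ and the labels determine $s_n$ for all large $n$. Then (4-1) determines $u_v$ for all descendants of the $v_n$. Since ranges of the same level are far apart, every infinite line of ancestors joins the $v_n$. So any other vertex has a last ancestor $v$, where $u_v=\gamma_v$, and (4-1) applies again.

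It remains to find the law of $y$. Given the frame and the $\gamma_v$ of levels less than $n$, the law of $s_n$ is $\epsilon_n$-close to $\kappa|\mathcal P_n$. Also $y\in G_{n-1}s_n$ with probability $1-O(\epsilon_n)$. The measure $\kappa$ is invariant, and the mesh of $G_{n-1}\mathcal P_n$ tends to $0$. Therefore $y$ has law $\kappa$ and is independent of the frame and of all the $\gamma_v$. Given these, the remaining variables of the model are independent of the $u_v$. The claim follows.

*Claim B.* $(X,\mu^{\mathbf 1},T)\ltimes_cY\approx_{O(\epsilon)}\mathcal M_{\mathbf 1}\ltimes Y$.

Let $\Psi$ be the bijection given by Proposition 4.1 for $\mathbf 1$. With probability $1-O(\epsilon)$ it preserves all labels. Restrict it to the invariant set where both cocycles are defined and all but finitely many labels are preserved. Put $h(w):=\lim_nG_n(\Psi w)G_n(w)^{-1}$. Then $(w,y)\mapsto(\Psi w,h(w)y)$ is equivariant and preserves $\kappa$ on the fibres. This proves the claim.

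Proposition 4.1 and the two claims give
$$(X,\mu^\kappa,T)\approx_{O(\epsilon)}(X,\mu^{\mathbf 1},T)\ltimes_cY.$$
We fix $\epsilon$ so that the error is less than $1$. By Lemma 1.3(ii), the product of $(X,\mu^\kappa,T)$ with $B$ has an invariant subset on which it is conjugate to the conservative ergodic transformation $R_\kappa$. So $(X,\mu^\kappa,T)$ is not totally dissipative.

By Lemma 1.1 it is conservative and of type $III_1$, and its product with $B$ is ergodic. That product is therefore conjugate to $R_\kappa$. By Lemma 1.4, so is $(X,\mu^\kappa,T)$ itself.

In the same way $(X,\mu^{\mathbf 1},T)$ is of type $III_1$ and is conjugate to $R$. We put $\mu:=\mu^{\mathbf 1}$ and transport $c$ by this conjugacy. This proves (i). Claims (ii) and (iii) follow from Proposition 5.3. $\square$

The ergodic transformations do not form a compact family. We get around this by passing to a wreath product.

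**Theorem 6.2.** *There is a Borel map $S\mapsto\mu^S$ from the ergodic measure preserving transformations of $[0,1]$ to the conservative Bernoulli shifts of type $III_1$ such that $(X,\mu^S,T)$ and $(X,\mu^{S'},T)$ are conjugate if and only if $S$ and $S'$ are isomorphic.*

*Proof.* Recording the binary digits of all the points $S^jt$ identifies $S$ with the shift on $Y_0:=(\{0,1\}^{\mathbb N})^{\mathbb Z}$, equipped with an invariant measure $\kappa_S$. The map $S\mapsto\kappa_S$ is Borel.

Let $\Gamma:=\mathbb Z\wr\mathbb Z=(\bigoplus_{\mathbb Z}\mathbb Z)\rtimes\mathbb Z$ act on $Y:=Y_0^{\mathbb Z}$. The $j$-th summand acts by the shift of $Y_0$ in the $j$-th coordinate, and the outer $\mathbb Z$ translates the coordinates. Let $\mathcal K$ consist of the measures $\kappa_0^{\otimes\mathbb Z}$, where $\kappa_0$ runs over all shift invariant probabilities on $Y_0$. This set is compact, and its members are ergodic already for the outer $\mathbb Z$.

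If $S$ and $S'$ are isomorphic, then so are the $\Gamma$-actions with measures $\kappa_S^{\otimes\mathbb Z}$ and $\kappa_{S'}^{\otimes\mathbb Z}$. Conversely, since $S$ is ergodic, the sets invariant under all the summands with $j\ne0$ are exactly the sets depending on the coordinate $0$. The summand $j=0$ acts on them as $S$. So the $\Gamma$-action determines $S$. It remains to apply Theorem 6.1(ii). $\square$

We identify a Bernoulli shift with the sequence $(\mu_i(0))\in(0,1)^{\mathbb Z}$.

**Corollary 6.3.**

(i) *The set of conjugate pairs of conservative Bernoulli shifts of type $III_1$ is complete analytic. In particular, it is not Borel.*

(ii) *These shifts are not classifiable up to conjugacy by countable structures.*

(iii) *There are two non-conjugate such shifts, each of which is a relatively probability preserving extension of the other.*

*Proof.* Conjugacy is analytic, because it is induced by the conjugation action of the Polish group of nonsingular transformations. So (i) follows from Theorem 6.2 and the complete analyticity of isomorphism of ergodic transformations [FRW]. Claim (ii) follows in the same way from [Hj] and [FoWe].

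For (iii), take two non-isomorphic ergodic transformations that are factors of each other [Ru]. Apply Theorem 6.1 with $\Gamma=\mathbb Z$ to the two corresponding measures on $Y_0$. $\square$

## 7. Concluding remarks and open problems

1. The marginals $\mu_i^S(1)$ are not bounded away from $0$, and the proof uses this to produce Poisson clouds. We do not know whether conjugacy remains non-Borel under the Doeblin condition $\inf_{i,a}\mu_i(a)>0$.

2. The fibres in Theorem 6.1 are probability preserving. Is conjugacy of all ergodic nonsingular transformations Borel reducible to conjugacy of Bernoulli shifts?

3. Proposition 5.3 concerns conjugacies of the shifts themselves. Does the Maharam extension of $(X,\mu^S,T)$, regarded only as an infinite measure preserving $K$-automorphism, still determine $S$?
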